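\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Up}{\Upsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathfrak F}
\newcommand{\Su}{\mathcal S}
\newcommand{\tu}{\tilde u}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title{Uniqueness and global structure of steady downstream water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all symmetric periodic gravity waves, with one crest per period, that travel downstream on a flow of constant vorticity $\Up\ge0$ over a flat bed. A wave of wave number $k$, crest height $H$ and relative crest speed $q_c>0$ exists if and only if $kq_c^2\coth(kH)+\Up q_c<g$, and it is then unique. If the conformal mean depth is at least half a wavelength, the global curve of Constantin, Strauss and V\u arv\u aruc\u a has no branch points and contains every such wave of that depth. For vorticity of either sign, branch points among regular waves are excluded for all but countably many depths.
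\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We classify the periodic steady water waves that propagate downstream on a current of constant vorticity, and whose profiles are symmetric and monotone between crest and trough. There is no restriction on the amplitude, the depth or the strength of the vorticity. We do not assume that the profile is a graph, or that the wave can be reached by continuation from a laminar flow.

For each vorticity $\Up$, period $L=2\pi/k$ and conformal mean depth $h$, Constantin, Strauss and V\u arv\u aruc\u a \cite[Theorems 3 and 5]{CSV} constructed global curves $\K_\pm^>$ of solutions issuing from laminar flows. Each curve consists of symmetric monotone waves until it reaches a self-intersecting profile; failing that, it becomes unbounded or approaches stagnation. The construction allows the curve to have branch points, and gives no information on waves lying off it.

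Later work has concentrated on bounds and on the end of the curve. Downstream waves on the curve are graphs and approach stagnation at the crest \cite{CSV2}. Bounds on slope and amplitude are found in \cite{SW,LWW,HS}, and limiting waves are studied in \cite{V}. For adverse vorticity there are overhanging and touching waves \cite{HW}, and Cadiot and Haziot \cite{CH} have followed one particular curve to self-intersection with computer assistance. Much less is known about uniqueness. For irrotational waves (see the survey \cite{T}) there are the computer-assisted deep-water results of Kobayashi \cite{Kob}, and a recent result near the extreme wave \cite{NE}. We know of no earlier global uniqueness theorem for periodic gravity waves with $\Up\neq0$.

Our main result, Theorem \ref{main}, is that for $\Up\ge0$ the height $H$ of the crest above the bed and the relative speed $q_c$ at the crest map the set of all downstream waves of period $L$ diffeomorphically onto the region
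\begin{equation}\label{region}
q_c>0,\qquad H>0,\qquad k\,q_c^2\coth(kH)+\Up q_c<g .
\end{equation}
Equality in the last condition is the dispersion relation, and $q_c=0$ is stagnation. Consequently the waves with given total head, mass flux or crest height form one analytic arc (Theorem \ref{arcs}). If $h\ge L/2$, the waves with given conformal mean depth also form one arc, which is the curve of \cite{CSV} (Theorem \ref{curve}). We have not been able to remove the condition $h\ge L/2$ from this last theorem. It is not needed in the others.

Section 2 sets up the problem and its linearization. In Section 3 we show, for every real $\Up$, that the waves form an analytic surface (Theorem \ref{manifold}). The proof compares nodal domains with the vertical velocity, a device used by Kozlov \cite{Ko} to prove simplicity of a second eigenvalue. Section 4 contains the main new ingredients, a bound on the hodograph of the flow and an explicit strict subsolution of the linearized problem. They come from a steady rotational analogue of Wu's formula for the pressure gradient at the surface \cite{Wu}. It involves a pressure function of the kind used in \cite{V,SW} and a pointwise inequality of the type in \cite{CC}. Section 5 proves nondegeneracy and deduces uniqueness by continuation, following a familiar scheme (see for instance \cite{FL}). Section 6 returns to the curve of \cite{CSV}. Section 7 shows that the sign condition on $\Up$ cannot be dropped, and records what remains open.

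\section{The free-boundary problem}

Fix $g,k>0$ and $\Up\in\mathbb R$, and put $L=2\ell=2\pi/k$. The fluid occupies an $L$-periodic domain $\Omega$ between the bed $Y=0$ and a curve $\Su$. The $L$-periodic stream function satisfies
\begin{equation}\label{ww}
\Delta\psi=\Up\ \text{ in }\Omega,\qquad \psi=-m\ \text{ on }Y=0,\qquad \psi=0,\quad |\nabla\psi|^2+2gY=Q\ \text{ on }\Su .
\end{equation}
We call a solution a \emph{regular wave} if
\begin{itemize}
\item $\Su$ is an embedded $C^{2,\alpha}$ curve in $Y>0$, symmetric about $X=0$;
\item $Y$ is nonincreasing and nonconstant along $\Su$ from the crest $(0,H)$ to the trough $(\ell,Y_t)$;
\item the outward normal derivative of $\psi$ is negative on $\Su$.
\end{itemize}
The set of regular waves, with $m$ and $Q$ free, is denoted by $\M$. For $\Up\ge0$ these are the \emph{downstream} waves. A positive normal derivative is reduced to a negative one by changing the signs of $\psi$, $m$ and $\Up$. It therefore suffices to discuss $\K_-^>$, which we call $\K(h)$.

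The surface of a regular wave is real-analytic \cite{KN}. By \cite[Lemmas 2 and 4]{CSV}, the derivative of $Y$ along $\Su$ is negative between crest and trough, the curvature is nonzero at these two points, and the regular waves are the solutions in the open sets $\mathcal V_-$ of that paper.

\subsection{Conformal coordinates}
As in \cite{CV}, there are a unique $h>0$ and a conformal map $z(\zeta)=X+iY$ of the strip $\{\zeta=x+iy:0<y<h\}$ onto $\Omega$ such that $z-\zeta$ is $L$-periodic, $Y=0$ on $y=0$, and $X$ is odd in $x$. We regard all functions as functions of $(x,y)$ too, and write $[\,\cdot\,]$ for the mean in $x$, taken on $y=h$ unless otherwise stated. Then $[Y]=h$. Let $\RR=(0,\ell)\times(0,h)$. Its \emph{top}, \emph{bottom}, \emph{left side} and \emph{right side} are understood to be closed segments. Subscripts $c$ and $t$ denote values at the crest $(0,h)$ and the trough $(\ell,h)$.

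Put $u=-\psi_Y$ and $v=-\psi_X$. On the top put $q=|\nabla\psi|$ and $J=-\psi_y=q|z'|>0$. There $(u+iv)z'=J$, that is,
\begin{equation}\label{top}
X_x=Ju/q^2,\qquad Y_x=-Jv/q^2 .
\end{equation}
In particular $u=q$ at the crest and trough. With $c=u(\ell,0)$, set
\[
U=c-\Up Y,\qquad f=u-U,\qquad F=f+iv .
\]
The function $F$ is holomorphic. Its imaginary part is positive on the open top and zero on the other sides, so $v>0$ in $\RR$. By the Hopf lemma and the Cauchy--Riemann equations,
\begin{equation}\label{mono}
f\ \text{ increases strictly along the path }\ (0,h)\to(0,0)\to(\ell,0)\to(\ell,h),\qquad f(\ell,0)=0 .
\end{equation}
Integrating $u$ beneath the crest and beneath the trough, we obtain
\begin{equation}\label{flux}
M(H)<-m<M(Y_t),\qquad\text{where } M(Y)=Y\sqrt{Q-2gY}+\tfrac12\Up Y^2 .
\end{equation}

\subsection{The linearized problem}
Since $\frac12|\nabla\psi|^2+gY$ is constant on $\Su$, its gradient there equals $\nu\,(v,u)$ for some function $\nu$. For a function $\varphi$ on the strip, define on the top
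\[
\LL\varphi=V\varphi-\varphi_y,\qquad V=\nu J/q^2 .
\]
As $\nabla\psi\cdot\nabla\varphi=-q^2\varphi_y/J$ on $\Su$, the two components of the definition of $\nu$ read
\begin{equation}\label{Luv}
\LL v=0,\qquad \LL u=gJ/q^2 .
\end{equation}
With \eqref{top} and the Cauchy--Riemann equations they give, on the top,
\begin{equation}\label{tang}
f_x=-\nu Y_x,\qquad v_x=(g-\Up u-\nu u)\,J/q^2 .
\end{equation}

Write $Y(x,h)=h+w(x)$, where $w\in C^{2,\alpha}$ is even, $L$-periodic and of mean zero. The data $(w,h,m)$ determine $z$ and $\psi$ through linear Dirichlet problems. Problem \eqref{ww} becomes
\[
\FF(w,h,m,Q):=\Big(\frac{J^2}{2|z'|^2}+gY-\frac Q2\Big)\Big|_{y=h}=0 .
\]
Near a regular wave, or a laminar flow with $J>0$, this is equivalent to the system of \cite{CSV}, by Theorem 1 there. Rescaling $y$ by $h$ shows that $\FF$ is a real-analytic map into the even $L$-periodic functions of class $C^{1,\alpha}$. We give $\M$ the topology of the variables $(w,h,m,Q)$. It is relatively open in $\FF^{-1}(0)$.

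Denote variations at a solution by dots, with $\dot z$ taken at fixed $\zeta$ and $\dot\psi$ at fixed $(X,Y)$. A surface point moves with velocity $\dot z+i\dot hz'$, and the outward normal is $iz'/|z'|$. Hence $\dot\psi$ is harmonic, and
\begin{equation}\label{lin}
\dot\psi|_{y=h}=J\big(\im(\dot z/z')+\dot h\big),\qquad \dot\psi|_{y=0}=-\dot m,\qquad \dot\FF=\frac{q^2}{J}\,\LL\dot\psi-\frac{\dot Q}2 .
\end{equation}
The function $\dot z/z'$ is holomorphic, periodic, and real on the bottom, with odd real part. It is determined by its imaginary part on the top, which can be any even function of mean zero. So $(\dot w,\dot h)\mapsto\dot\psi|_{y=h}$ is an isomorphism onto the even periodic $C^{2,\alpha}$ functions, and
\begin{equation}\label{hdot}
\dot h=[\dot\psi/J] .
\end{equation}
On harmonic functions vanishing on the bottom, $-\LL$ is a compact perturbation of the invertible Dirichlet--Neumann operator. Therefore $D\FF$ is Fredholm of index $2$.

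At a regular wave, we associate with each element of $\ker D\FF$ the function
\[
\varphi=\dot\psi-\beta u,\qquad \beta=\dot Q/2g .
\]
By \eqref{Luv} it satisfies
\begin{equation}\label{phi}
\varphi\ \text{is harmonic, even and $L$-periodic},\qquad \LL\varphi=0,\qquad \varphi|_{y=0}=-\dot m-\beta u .
\end{equation}
Thus $\varphi$ is analytic on $\overline\RR$ and, by \eqref{mono}, monotone on the bottom. Since $u$ is not constant there, $\varphi\equiv0$ only for the zero variation. Differentiating $q^2=Q-2gY$ at the crest and trough gives
\begin{equation}\label{ends}
\varphi_c=-q_c^2\,\dot q_c/g,\qquad \varphi_t=-q_t^2\,\dot q_t/g .
\end{equation}

\section{Nodal analysis}

In this section $\Up$ is arbitrary, so the waves may overhang and have critical layers.

\begin{theorem}[The Surface of Waves]\label{manifold}
The set $\M$ is a two-dimensional real-analytic manifold, and $(q_c,q_t)$ are local coordinates near each of its points. For all $h>0$ outside a countable set, the regular waves of conformal mean depth $h$ form a one-dimensional submanifold. For such $h$, the curve $\K(h)$ has no branch point in $\M$.
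\end{theorem}

Here and below, branching refers to even $L$-periodic solutions, as in \cite{CSV}. Let $\varphi\not\equiv0$ satisfy \eqref{phi}. A \emph{nodal domain} is a component of $\{\varphi\ne0\}$ in $\overline\RR$. Put
\[
\EE(\xi)=\iint_\RR|\nabla\xi|^2-\int_0^\ell V\xi(x,h)^2\,dx .
\]
If a nodal domain $N$ misses the bottom, then $\varphi_N=\varphi\mathbf 1_N$ is Lipschitz, and $\EE(\varphi_N)=0$ by Green's formula. If $\xi$ is Lipschitz and vanishes on the left side and the bottom, and $v_\varepsilon=v+\varepsilon$ with $\varepsilon>0$, integration by parts gives Picone's identity
\begin{equation}\label{picone}
\iint_\RR v_\varepsilon^2\Big|\nabla\frac{\xi}{v_\varepsilon}\Big|^2=\iint_\RR|\nabla\xi|^2-\int_{\rm top}V\xi^2\frac{v}{v_\varepsilon}\,dx+\frac1\varepsilon\int_{\rm right}\xi^2f_y\,dy .
\end{equation}

\begin{lemma}[Nodal Domains]\label{nodal}
Every nodal domain meets the top or the bottom. Every nodal domain meets the left side or the right side.
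\end{lemma}

\begin{proof}
The first statement is the maximum principle, since $\varphi$ is even about both vertical sides. A nodal domain that meets the bottom contains a bottom corner, by monotonicity. It remains to exclude a nodal domain $N$ that misses the bottom and both vertical sides. Take $\xi=\varphi_N$ in \eqref{picone} and let $\varepsilon\to0$. The right-hand side tends to $\EE(\varphi_N)=0$. By Fatou's lemma $\varphi_N$, and hence $\varphi$, is a nonzero multiple of $v$. This is impossible, since $\varphi$ is even and $v$ is odd.
\end{proof}

\begin{lemma}[A Zero at the Crest]\label{crest}
If $\varphi_c=0$, there are nodal domains $N_0$, $N_1$ of opposite signs such that:
\begin{itemize}
\item[(i)] $N_1$ contains the points $(x,h)$ with $x>0$ small, misses the left side and meets the right side;
\item[(ii)] $N_0$ meets the bottom;
\item[(iii)] a nodal domain other than $N_1$ that meets the top misses the left side and the bottom.
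\end{itemize}
\end{lemma}

\begin{proof}
The leading Taylor term of $\varphi$ at the crest is harmonic and even in $x$. Because $\varphi_y=V\varphi$, its $y$-derivative vanishes on $y=h$. It is therefore a multiple of $\re(\zeta-ih)^{2n}$ with $n\ge1$. Short segments issuing from the crest at the angles $0$ and $\pi/2n$ below the top then lie in nodal domains $N_1$ and $N_0$ of opposite signs.

Suppose that $N_1$ meets the left side. Continue the first segment, by a simple arc in $N_1$, until it first reaches that side. This arc and the left side enclose $N_0$, which then misses the top and the bottom. That contradicts Lemma \ref{nodal}, and the same lemma now gives (i).

If $N_0$ met the top, an arc in $N_0$ continuing the second segment would likewise cut $N_1$ off from the right side. So $N_0$ misses the top, and (ii) follows. Finally, an arc in another nodal domain from the top to the left side or the bottom would separate the crest from the points of $N_1$ on the right side. This proves (iii).
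\end{proof}

\begin{proof}[Proof of Theorem \ref{manifold}]
Suppose that $\varphi\not\equiv0$ and $\varphi_c=\varphi_t=0$. The mirror image of Lemma \ref{crest}(i), proved in the same way, provides a nodal domain that meets the top and the left side. This contradicts (i) and (iii). By \eqref{ends}, the map $\ker D\FF\to\mathbb R^2$ given by $(\dot q_c,\dot q_t)$ is therefore injective. As the index is $2$, this map is bijective and $D\FF$ is onto. The implicit function theorem gives the first assertion. The others follow because the real-analytic function $h$ on $\M$ has only countably many critical values \cite{SS}.
\end{proof}

\section{The flow beneath a downstream wave}

In Sections 4--6 we assume that $\Up\ge0$. Fix a regular wave.

For a periodic function $p$, let $Pp$ be the harmonic function on the strip that equals $p$ on $y=0$ and has zero normal derivative on $y=h$. The operator $P$ preserves order. Let $\NN$ multiply the $n$th Fourier mode by $nk\tanh(nkh)$. Separation of variables shows that every periodic harmonic function $\Theta$ satisfies
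\begin{equation}\label{rep}
\Theta_y=\NN\Theta+P\big(\Theta_y|_{y=0}\big)\qquad\text{on }y=h .
\end{equation}
Define
\begin{equation}\label{Gam}
\Gamma(p)=2p\,\NN p-\NN(p^2),\qquad\text{so that}\quad \Gamma(p)(x_0)=-\NN\big((p-p(x_0))^2\big)(x_0).
\end{equation}
Since $\NN$ is the Dirichlet--Neumann operator with a Neumann condition on the bottom, the Hopf lemma gives $\Gamma(p)>0$ for nonconstant $p$. For the same reason $\Gamma(p_1)\ge\Gamma(p_2)$ if $|p_1(x)-p_1(x')|\ge|p_2(x)-p_2(x')|$ for all $x,x'$. We apply $\Gamma$ to traces on the top unless otherwise stated. Put
\[
a=P\big(Y_y|_{y=0}\big)>0,\qquad b=P\big(uY_y|_{y=0}\big),\qquad J_0=b-\Up Ya,\qquad \tu=u+\tfrac12\Up Y .
\]

\begin{lemma}[Surface Inequalities]\label{surf}
We have $\Up(q_c+q_t)<2g$. On the top, $u$ is increasing and
\begin{gather}
u\ge q_c+\tfrac12\Up(H-Y),\qquad J\ge q_c+\tfrac12\Up(H-Y),\label{low}\\
J=J_0-\tfrac12\Up\,\Gamma(Y),\qquad J\le J_0\le Ua,\label{JJ}\\
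\nu J_0-(g-\Up u)a\ \ge\ \Gamma(\tu)\,J_0/J\ >\ 0 .\label{key}
\end{gather}
In particular $\Su$ is a graph, and $U>0$ on $\Su$.
\end{lemma}

\begin{proof}
By \eqref{mono}, $\Up(H-Y_t)<q_t-q_c$. Since $2g(H-Y_t)=q_t^2-q_c^2$, this is the first claim (compare \cite{LWW}).

Fix a point of the top, and let $Y^0$, $\tu^0$ be the values of $Y$, $\tu$ there. The function $\Theta=\psi-\frac12\Up(Y-Y^0)^2$ is harmonic, and $\Theta_y=(\Up Y^0-u)Y_y$ on the bottom. At the chosen point \eqref{rep} reads $-J=\frac12\Up\Gamma(Y)-J_0$. Also $b\le ca$, because $u\le c$ on the bottom. This proves \eqref{JJ}.

Next take
\[
\Theta=\tfrac12|\nabla\psi|^2+gY-\tfrac12\Up\psi-(\tu-\tu^0)^2 .
\]
It is harmonic, because $\frac12\Delta|\nabla\psi|^2=|\nabla u|^2+|\nabla f|^2=2|\nabla\tu|^2+\frac12\Up^2$ in the physical variables. On the bottom $v=0$ and $u_Y=-\Up$, so $\Theta_y=(g-\Up\tu^0+\frac12\Up u)Y_y$. With $\sigma=\nu+\frac12\Up$, formula \eqref{rep} gives
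\begin{equation}\label{sigma}
\sigma J=A+\Gamma(\tu),\qquad A=(g-\Up\tu)a+\tfrac12\Up b=(g-\Up u)a+\tfrac12\Up J_0 .
\end{equation}
By \eqref{mono}, $u>q_c+\Up H$ on the bottom, so $b\ge(q_c+\Up H)a$. Using $u\le q$ and $2g(H-Y)=q^2-q_c^2$ on the top, we find
\[
\frac Aa\ge g-\Up q+\frac{\Up q_c}2+\frac{\Up^2(H-Y)}2=g\Big(1-\frac{\Up q}{2g}\Big)^2+\frac{\Up q_c}2\Big(1-\frac{\Up q_c}{2g}\Big)>0 .
\]
The left side of \eqref{key} is $\sigma J_0-A=A(J_0/J-1)+\Gamma(\tu)J_0/J$. Moreover $\sigma>0$, and $\tu_x=-\sigma Y_x$ by \eqref{tang}. Hence $\tu$ and $u$ are strictly increasing on the top, and \eqref{key} and the first part of \eqref{low} follow.

For the second part, put $U_1=2q_c+\Up(H-Y)$ and $G=2uU_1-U_1^2-2\Up\psi$. In the physical variables,
\[
G_Y=2U_1f_Y,\qquad \Delta G=-4\Up f_Y=-2\Up G_Y/U_1,\qquad \Delta(\psi/U_1)=-\Up G/U_1^3 .
\]
We have just shown that $G\ge0$ on $\Su$, and $G_Y=0$ on the bed. So $G\ge0$ in $\Omega$, and $\psi/U_1$ is superharmonic. On the bed $\psi/U_1\ge H/2\ge h/2$ by \eqref{flux}. Therefore $\psi/U_1\ge(h-y)/2$, which gives $J\ge U_1/2$.
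\end{proof}

\begin{lemma}[The Hodograph]\label{hod}
On the top, $|F|\ge f_t>0$ and $q<U+U_c\le2U$.
\end{lemma}

\begin{proof}
Since $u$ increases and $\Up q_c<g$, the part of the top where $\Up u\le g$ is an interval $[0,x_1]$. On it, \eqref{JJ} and \eqref{key} give
\begin{equation}\label{nuU}
\nu U\ge g-\Up u .
\end{equation}
From $|F|^2=q^2-2uU+U^2$ and \eqref{tang} we get $(|F|^2)_x=2Y_x(\nu U-g+\Up u)$. So $|F|$ is nonincreasing on $[0,x_1]$.

On $(x_1,\ell]$, if this is nonempty, $\Up q>g$ and $(q-U)_x=(\Up-g/q)Y_x\le0$. Now $|F|\ge q-U$ everywhere, with equality at the trough. Together these facts give $|F|\ge f_t$ and $q-U\le|F_c|=U_c-q_c$ on the whole top.
\end{proof}

\begin{lemma}[A Strict Subsolution]\label{sub}
There is an even periodic harmonic function $\chi$ with $\LL\chi\ge\Gamma(\tu)J_0/q^2>0$ such that every solution of \eqref{phi} satisfies
\begin{equation}\label{green}
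-[\varphi\,\LL\chi]=\beta\kappa,\qquad\text{where }\ \kappa=\tfrac12\big[\,a|_{y=0}\ \Gamma(f|_{y=0})\big]>0 .
\end{equation}
\end{lemma}

\begin{proof}
Since $a_y=0$ on $y=h$, there is a periodic holomorphic function $a+ia^*$ with $a^*=0$ on $y=h$. Set
\[
\chi=b-ca-\re\big(F\,(a+ia^*)\big)=b-(c+f)a+va^* .
\]
On the bottom $\chi=0$. On the top
\[
\chi=J_0-ua,\qquad \chi_y=-f_ya+va^*_y=(va)_x .
\]
By \eqref{tang},
\[
\LL\chi=\frac J{q^2}\big(\nu J_0-(g-\Up u)a\big)-va_x .
\]
The harmonic function $Y_x$ is nonpositive in $\RR$ and zero on the bottom, so $a_x=Y_{xy}\le0$ there. Also $a_x=0$ on the vertical sides and $a_{xy}=0$ on the top. Hence $a_x\le0$ in $\overline\RR$, and the bound on $\LL\chi$ follows from \eqref{key}.

The mean of $\chi_y$ is zero on the top, hence also on the bottom. Green's formula therefore gives
\[
-[\varphi\LL\chi]=[\varphi\chi_y]_{y=0}=-\beta\,[f\chi_y]_{y=0}.
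\]
On the bottom $(Pp)_y=-\NN p$. Thus $a^*_x=\NN a$ and $\chi_y=-\NN(fa)+f\NN a+f_xa^*$ there. Integrating by parts and using the symmetry of $\NN$, we get
\[
[f\chi_y]_{y=0}=\big[-af\NN f+\tfrac12f^2\NN a\big]_{y=0}=-\kappa .\qedhere
\]
\end{proof}

\section{Existence and uniqueness theory}

\begin{theorem}[Classification]\label{main}
Let $g,k>0$ and $\Up\ge0$. A regular wave of period $2\pi/k$ with crest speed $q_c>0$ and crest height $H>0$ exists if and only if
\[
k\,q_c^2\coth(kH)+\Up q_c<g ,
\]
and it is then unique. The map $(q_c,H)$ is a real-analytic diffeomorphism of $\M$ onto the region \eqref{region}.
\end{theorem}

We need two more lemmas. The first limits the oscillation of $\varphi$ on the side of the trough.

\begin{lemma}[One Domain at the Trough]\label{one}
If $\varphi\not\equiv0$ satisfies \eqref{phi}, at most one nodal domain misses both the left side and the bottom.
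\end{lemma}

\begin{proof}
Let $r=f_t$, and let $D$ be the upper half of the open disc of radius $r$ about the origin. By \eqref{mono} and Lemma \ref{hod}, $F$ maps the three lower sides of $\RR$ bijectively onto $[f_c,r]\supset[-r,r]$. It maps the top into $\{\im F\ge0,\ |F|\ge r\}$. By the argument principle, $F$ maps an open subset of $\RR$ conformally onto $D$. The inverse extends continuously to $(-r,r)$. It carries $(0,r)$ onto the open right side, and $(-r,0]$ into the bottom and the left side.

Let $\xi$ be as in \eqref{picone}, and let $W=\xi\circ F^{-1}\in H^1(D)$. In $D$ the function $v$ is the vertical coordinate, and the analogue of \eqref{picone} is
\[
\iint_Dv_\varepsilon^2\Big|\nabla\frac W{v_\varepsilon}\Big|^2=\iint_D|\nabla W|^2-\int_0^\pi W(re^{i\theta})^2\frac v{v_\varepsilon}\,d\theta+\frac1\varepsilon\int_0^rW^2\,df .
\]
By conformal invariance, its left side is at most that of \eqref{picone}. The last terms of the two identities are equal. Subtracting and letting $\varepsilon\to0$, we obtain
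\[
\EE(\xi)\ge\iint_D|\nabla W|^2-\int_0^\pi W(re^{i\theta})^2\,d\theta .
\]
Since $W=0$ for $\theta=\pi$, we may write $W(\rho e^{i\theta})=\sum_{n\ge0}W_n(\rho)\cos(n+\frac12)\theta$. Then
\[
\iint_D|\nabla W|^2=\frac\pi2\sum_n\int_0^r\Big(W_n'^2+\frac{(n+\frac12)^2}{\rho^2}W_n^2\Big)\rho\,d\rho\ \ge\ \frac\pi2\sum_n(n+\tfrac12)W_n(r)^2 .
\]
Hence $W_0(r)=0$ implies $\EE(\xi)\ge\frac13\iint_D|\nabla W|^2$.

Suppose that two nodal domains $N$, $N'$ miss the left side and the bottom. Some nontrivial combination $\xi$ of $\varphi_N$ and $\varphi_{N'}$ has $W_0(r)=0$, and it satisfies $\EE(\xi)=0$. Then $W\equiv0$, so $\xi$ vanishes on the right side. But $N$ and $N'$ both meet that side by Lemma \ref{nodal}, a contradiction.
\end{proof}

\begin{lemma}[Compactness]\label{comp}
A sequence of regular waves along which $(q_c,H)$ converges in $(0,\infty)^2$ has a subsequence converging with all derivatives. The limit is a regular wave, or a laminar flow with $J>0$ and $kq_c^2\coth(kH)+\Up q_c=g$.
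\end{lemma}

\begin{proof}
The constants $Q=q_c^2+2gH$ are bounded. By \eqref{flux}, $m$ is bounded and $Y_t$ is bounded away from zero, and we have $Y_t\le h\le H$. Since $Y\le Hy/h$, we have $a\le H/h$. Also $U\le U_t<q_t$ on the top. So \eqref{low} and \eqref{JJ} give $q_c\le J\le q_tH/h$. Therefore
\[
\log|z'|=\log J-\tfrac12\log(Q-2gY)
\]
is bounded on the top. It is then bounded in the strip, being harmonic with zero normal derivative on the bottom.

Now $\psi_{xx}+\psi_{yy}=\Up|z'|^2$ with constant boundary values, so $\psi$ is bounded in $C^{1,\alpha}$. The displayed formula then bounds $\log|z'|$, and hence $\log z'$, in $C^{0,\alpha}$. Repeating the argument with Schauder estimates bounds all derivatives. A subsequence thus converges to a solution with $J>0$ and a monotone profile, which is a graph by \eqref{top} and \eqref{low}. This is a regular wave unless it is laminar.

In the laminar case, $V\to(g-\Up q_c)/q_c^2$ uniformly. For each wave, Green's formula for $v$ and $\sin kx\sinh ky$ gives
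\[
\int_0^\ell(V-k\coth kh)\,v\sin kx\,dx=0 .
\]
So $V$ takes the value $k\coth kh$, and the stated relation holds in the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Nondegeneracy.} Suppose that a nonzero tangent vector to $\M$ has $\dot q_c=\dot H=0$. Then $\beta=0$ and $\varphi_c=0$. On the bottom $\varphi$ is constant, with the sign of $N_0$ by Lemma \ref{crest}(ii). Thus $N_1$ misses the bottom as well as the left side. By Lemma \ref{crest}(iii) and Lemma \ref{one}, no other nodal domain meets the top. So $\varphi$ does not change sign there, and $[\varphi\LL\chi]\ne0$. This contradicts \eqref{green}. Hence $(q_c,H)$ is a local diffeomorphism on $\M$, and so is $(Q,H)$.

\emph{Continuation.} Fix $Q>0$, and let $\M_Q$ be the set of regular waves with this value of $Q$. For $0<H<Q/2g$ put
\[
d(H)=g-\Up\sqrt{Q-2gH}-k(Q-2gH)\coth(kH).
\]
Then $d'>0$, and $d$ runs from $-\infty$ to $g$. Let $H_*$ be its zero. We must show that $H$ maps $\M_Q$ bijectively onto $(H_*,Q/2g)$.

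This map is a local diffeomorphism. By Lemma \ref{comp} it is proper over each of the intervals $(0,H_*)$ and $(H_*,Q/2g)$. On each interval the number of preimages is therefore finite and constant.

The function $M$ is increasing on $[0,Q/3g]$, so \eqref{flux} forces $H>Q/3g$. Hence there are no waves with $H<H_*$. Because the map is open, there are none with $H=H_*$ either. By Lemma \ref{comp}, any sequence in $\M_Q$ with $H\downarrow H_*$ then converges to the laminar flow of depth $H_*$.

\emph{Counting.} Write $-m=M(h)+\mu$. For our fixed $Q$, the equation $\FF=0$ has the trivial solution $(w,\mu)=(0,0)$ for each $h\in(0,Q/2g)$. Let $q=\sqrt{Q-2gh}$. By \eqref{lin}, the derivative in $(w,\mu)$ there sends $(0,1)$ to the constant $q/h$, and $(\cos nkx,0)$ to
\[
\big(g-\Up q-nkq^2\coth(nkh)\big)\cos nkx .
\]
At $h=H_*$ the coefficient vanishes only for $n=1$, and $d'(H_*)>0$ is the transversality condition. By the Crandall--Rabinowitz theorem \cite{CR}, the nearby nontrivial solutions form one curve, with $w=s\cos kx+o(s)$ in $C^{2,\alpha}$. For small $|s|$ they are regular waves exactly when $s>0$. On this arc $H$ is locally injective, hence injective. So the number of preimages over $(H_*,Q/2g)$ is one.
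\end{proof}

Let $q_\infty$ be the positive root of $kq^2+\Up q=g$. The region \eqref{region} is $\{0<q_c<q_\infty,\ H>H_0(q_c)\}$, where $H_0$ increases from $0$ to $\infty$. By Lemma \ref{comp}, the waves converge to a laminar flow as $(q_c,H)$ approaches a point of the graph of $H_0$.

\begin{theorem}[Monotonicity and Global Arcs]\label{arcs}
Let $\Up\ge0$.
\begin{itemize}
\item[(i)] The tangent vector with $\dot q_c=0$, $\dot H=1$ has $\dot q_t>0$, $\dot m<0$, and $\varphi\le0$ on the top.
\item[(ii)] The regular waves with a prescribed value of any one of $H>0$, $Q>0$, $m<0$ form a single real-analytic arc. It is parametrized by $q_c$ in an interval $(0,q^*)$, and ends at a laminar flow as $q_c\uparrow q^*$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Here $\beta=1$ and $\varphi_c=0$. By Theorem \ref{manifold}, $\dot q_t$ never vanishes. Since $q_t>q_c$ and $q_t\to q_c$ as $H\downarrow H_0(q_c)$, it is positive. So the trough lies in a negative nodal domain $N_t$.

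The function $\varphi$ decreases along the bottom. If $N_1$ were positive, it would miss the bottom, since it misses $(0,0)$. Then $N_1$ and $N_t$ would contradict Lemma \ref{one}, in view of Lemma \ref{crest}(iii). Thus $N_1$ is negative and $N_0$ is positive. By Lemma \ref{crest}(ii), $-\dot m>u>0$ at some point of the bottom.

Suppose that a positive nodal domain $N$ meets the top. It misses the left side and the bottom, and so meets the right side. It therefore separates the trough from the crest, and $N_t\ne N_1$. Now $N$ and $N_t$ contradict Lemma \ref{one}.

(ii) For $H$ and $Q$ this is read off from \eqref{region}. At fixed $q_c$, part (i) and \eqref{flux} show that $-m$ increases, with positive derivative, from $q_cH_0+\frac12\Up H_0^2$ to $\infty$. The lower limit increases from $0$ to $\infty$ with $q_c$, so it equals the prescribed $-m$ at exactly one $q^*$. This gives the arc. As $q_c\uparrow q^*$, the height $H$ stays bounded by \eqref{flux}, and Lemma \ref{comp} gives the laminar limit.
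\end{proof}

In particular, for constant $\Up\ge0$, the waves of fixed mass flux constructed by Constantin and Strauss \cite{CS} lie, up to translation, on one analytic arc.

\section{The global bifurcation curve}

\begin{theorem}[Uniqueness of the Global Curve]\label{curve}
Let $\Up\ge0$ and $h\ge L/2$, and let $q^*>0$ solve $kq^2\coth(kh)+\Up q=g$. Then $\K(h)$ is the set of all regular waves of conformal mean depth $h$. It has no branch points, and $q_c$ is a real-analytic diffeomorphism of $\K(h)$ onto $(0,q^*)$.
\end{theorem}

The proof rests on a quantitative form of Lemma \ref{sub}.

\begin{lemma}[Deep Water]\label{deep}
If $kh\ge\pi$, then $\Gamma(\tu)JJ_0>\kappa q^2$ on the top.
\end{lemma}

\begin{proof}
\emph{Step 1: bounds on $a$ and $J_0$.} Let $G>0$ be periodic and harmonic, with $G_y=0$ on the bottom. Its Fourier coefficients on the top are at most $[G]$ in modulus. So on the bottom
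\[
\big|G/[G]-1\big|\le2\sum_{n\ge1}\sech n\pi<0.181 .
\]
With $G=X_x$ we get $a\le1.181$ on the bottom. In the same way $|a-1|\le2\sum\sech^2n\pi<0.015$ on the top. By Lemma \ref{hod} we may also take $G=U_c-f$, which equals $U_c$ at $(\ell,0)$. This gives $f\ge-0.443\,U_c$ on the bottom. Hence, on the top,
\begin{equation}\label{J0}
J_0\ge(U-0.443\,U_c)\,a\ge0.54\,U\ge0.27\,q .
\end{equation}

\emph{Step 2: bounds on $\kappa$.} Write $\Var p=[p^2]-[p]^2$. Splitting off from $\NN$ the multiplier $|n|k$, we have $\Gamma(p)(x_0)=[K(x_0-\cdot)\,(p-p(x_0))^2]$, where
\[
K(s)=\frac k{2\sin^2(ks/2)}+\sum_{n\ge1}\frac{4nk\cos nks}{e^{2nkh}+1}\ge0.49\,k .
\]
So $\Gamma(\tu)\ge0.49\,k\Var\tu$. The Fourier coefficients of $f$ on the bottom are $\sech(nkh)$ times those on the top, so
\[
\kappa\le1.181\,[f\NN f]_{y=0}\le1.181\,k\sech^2\!\pi\ \Var f\le0.0088\,k\Var f .
\]
The harmonic function $X-x$ vanishes on the vertical sides of $\RR$. Its $y$-derivative $-Y_x$ is zero on the bottom and nonnegative on the top. So $X\ge x$ in $\RR$. Since $\im(F(z-\zeta))$ has mean zero, $[f(Y-h)]=-[v(X-x)]\le0$. As $\tu=f-\frac12\Up Y+c$, it follows that $\Var f\le\Var\tu$.

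By \eqref{tang} and the mean value theorem, $\nu=2g/(q_c+q_t)-\Up>0$ at some point of the top. There $J_0\le q_ta$ and $u\le q_t$, so \eqref{key} gives $\Gamma(\tu)\le ga\le1.015\,g$. Altogether,
\begin{equation}\label{kap}
\kappa\le0.018\min\Gamma(\tu)<0.019\,g .
\end{equation}

\emph{Step 3: conclusion.} Fix a point of the top. If $J\ge J_0/3$ there, then $JJ_0\ge0.024\,q^2$ by \eqref{J0}, and \eqref{kap} finishes the proof.

Otherwise $\Up\,\Gamma(Y)>\frac43J_0$ by \eqref{JJ}. By \eqref{low} we have $J\ge\Up q^2/4g$, so it suffices to prove
\[
\Up J_0\,\Gamma(\tu)>4g\kappa .
\]
This follows from \eqref{kap} if $\Up J_0>0.072\,g$. If not, \eqref{J0} gives $\Up U_c<0.134\,g$. On the whole top, $U\le U_c+\Up q^2/2g$ and $q<U+U_c$. So $\tau=\Up q/g$ satisfies $\tau-\tau^2/2<0.268$. At the crest $\tau<0.134$, and by continuity $\tau<0.32$ everywhere.

It follows that $q<2.39\,U_c$ and $U<1.39\,U_c$. By \eqref{nuU}, $\sigma\ge\nu\ge0.48\,g/U_c$ on the whole top. Since $\tu_x=-\sigma Y_x$, this implies $\Gamma(\tu)\ge0.23\,g^2\Gamma(Y)/U_c^2$. At our point, therefore,
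\[
\Up J_0\,\Gamma(\tu)>\tfrac43\,(0.23)(0.54)^2g^2>0.089\,g^2>4g\kappa .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{curve}]
At a wave with $kh\ge\pi$, take the tangent vector of Theorem \ref{arcs}(i). Lemmas \ref{sub} and \ref{deep} give $\LL\chi>\kappa/J$. Since $\varphi\le0$ on the top and $\beta=1$, identity \eqref{green} yields $[-\varphi/J]<1$. On the other hand, by Jensen's inequality,
\[
[u/J]=[\re(1/z')]=[1/X_x]_{y=0}\ge1 .
\]
By \eqref{hdot}, $\dot h=[(u+\varphi)/J]>0$. Thus $\partial h/\partial H>0$ at fixed $q_c$ wherever $h\ge L/2$.

At fixed $q_c$ we have $h\to H_0(q_c)$ as $H\downarrow H_0(q_c)$. We also have $h\ge Y_t\to\infty$ as $H\to\infty$, because $q_cH<Y_t\sqrt Q+\frac12\Up Y_t^2$ by \eqref{flux}. A given level $h_0\ge L/2$ can only be crossed upwards. It is therefore attained exactly once if $H_0(q_c)<h_0$, and never if $H_0(q_c)>h_0$. It is not attained if $H_0(q_c)=h_0$ either, since it would then be attained for slightly larger $q_c$. So the regular waves of depth $h_0$ form an analytic submanifold of $\M$, parametrized by $q_c\in(0,q^*)$.

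By \cite[Theorem 3]{CSV2}, alternative $(A_1)$ of \cite[Theorem 5]{CSV} holds when $\Up\ge0$. This says that $\K(h_0)$ consists of regular waves, and eventually leaves every bounded set on which $q_c$ is bounded away from zero. Hence $\K(h_0)$ is a connected subset of our arc. It starts at the laminar end $q_c=q^*$, and $q_c\to0$ along it. So it is the whole arc.
\end{proof}

Replacing $k$ by $nk$, we see that the same conclusion holds, among waves of period $L/n$, for the higher modes of \cite{CSV} as soon as $nkh\ge\pi$.

\section{Further remarks and conjectures}

Theorem \ref{main} is false without a restriction on $\Up$. To see this, take $k=1$ and $\Up=-1$ in the equations $F_1=F_2=0$ of \cite[Section 3]{CSV}. In their variables $(\lambda,\mu,w)$ one has $q_c^2=\mu+\lambda^2-2gw(0)$. These equations and their derivatives depend continuously on $(g,1/h)$ up to $g=0$, $h=\infty$. In that limit $\lambda=-1$ is a simple bifurcation point, and substitution gives
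\[
w=s\cos x+\tfrac14s^2\cos2x+O(s^3),\qquad \lambda=-1+\tfrac18s^2+O(s^3),\qquad \mu=\tfrac12s^2+O(s^3).
\]
Thus $q_c=1+s^2/8+O(s^3)$, in agreement with the explicit solutions used in \cite{HW}. Fix a small $s>0$. The local curve depends continuously on the parameters. So for small positive $g$ and $1/h$ there is a regular wave with $q_c^2-q_c>g$, which violates \eqref{region}.

Two questions about downstream waves are not settled here. We conjecture that Theorem \ref{curve} holds for every $h>0$. By Theorem \ref{main} it would suffice to prove $\partial h/\partial H>0$ throughout \eqref{region}; for $h<L/2$ we have only the conclusion of Theorem \ref{manifold}. We also expect each arc in Theorem \ref{arcs} to have a single limit as $q_c\to0$. Our linear theory requires $q_c>0$ and does not prove this.

\end{document}
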